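\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fo}{\mathfrak o}
\newcommand{\sA}{\mathsf A}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\qm}{\mathrm{qm}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\PE}{PE}
\DeclareMathOperator{\rk}{rk}
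\DeclareMathOperator{\Frac}{Frac}

\title{Twisted Quantum $K$-Rings of Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use stable maps to construct a rational quantum difference equation for symplectic resolutions that need not be GIT quotients. Let $X$ be a polarized conical symplectic resolution with finitely many fixed points under a Hamiltonian torus, and suppose that its complete invariant curves have primitive weights. We show that the twisted $S_n$-equivariant quantum $K$-theory of $X$ has a distinguished input at which the $q$-shift operators are finite products of wall-crossing operators, each rational in the Novikov variables. This extends the wall-crossing description of Okounkov--Smirnov beyond quiver varieties, in particular to $T^*(G/P)$ in every Lie type and, by restriction, to Slodowy varieties.

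For quiver varieties with finitely many fixed points, the construction needs no condition on weights and recovers the quasimap difference equation up to a scalar.
\end{abstract}

\section*{Introduction}

Quantum $K$-theory comes in two versions. The version of Givental and Lee \cite{Lee} uses stable maps. It is intrinsic to the target, but few of its rings have been computed. The other version uses quasimaps \cite{CKM,Ok} and requires a presentation of the target as a GIT quotient. For Nakajima quiver varieties, Okounkov and Smirnov \cite{OS} determined its $q$-difference equation: it is a finite product of rational operators, one for each wall of a periodic hyperplane arrangement. Its $q\to1$ limit is the source of the Bethe Ansatz description of quasimap rings \cite{PSZ,KPSZ}.

One would like this structure for symplectic resolutions in general, and many of them have no known GIT presentation. The difficulty is noted in the introduction of \cite{OS}: stable maps lack the self-duality on which the quasimap arguments rest. Aganagic \cite[\S3.5.4]{Ag} points out the resulting gap for Coulomb branches. H.~Liu \cite{Liu} tried to restore self-duality by a determinantal twisting. He found that the small $J$-function then has the required boundedness for $T^*\mathbb P^N$, but that this breaks down for flag varieties. Huq-Kuruvilla \cite{HK} introduced twisted quantum $K$-rings, asked how quasimap rings relate to them, and answered the question for $T^*\mathbb P^N$.

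We show that the twisting suffices if one also leaves the origin of Givental's $S_n$-equivariant theory. The first step applies to any target. Let $V(Q,q)$ be the fundamental solution at a permutable input $t$, so that the $J$-function is $(1-q)V1$.

\begin{thm*}
For any type-I twisting and any $t$, the $q$-shift operators of Iritani--Milanov--Tonita \cite{IMT} are ordered products of operators $B_s^{-1}$ indexed by real divisor classes $s$, followed by a line bundle. Each $B_s$ is an explicit two-point function, and $B_0$ is the quantum pairing.
\end{thm*}

Now let $X$ be a polarized conical symplectic resolution on which a Hamiltonian torus $\sA$ has finitely many fixed points. Twist by the level structure of the polarization. Call $t$ \emph{balanced} if the normalized matrix of the quantum pairing stays bounded at infinity in $\sA$. Our main result is the following (Theorems \ref{rational} and \ref{exist}).

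\begin{thm*}
If the complete invariant curves in $X$ have primitive $\sA$-weights, then a balanced input exists. Whenever balanced inputs exist, they all give the same $V$ up to a scalar factor. For a suitable choice of that factor and every ample $P$,
\[
P^{-1}V(Qq^P,q)=V(Q,q)\,B_{s_1}(Qq^{s_1})^{-1}\cdots B_{s_k}(Qq^{s_k})^{-1}P^{-1}.
\]
Here $s_1,\dots,s_k$ are the points where the segment $[0,P)$ meets a periodic, locally finite hyperplane arrangement, and each $B_s$ is a rational function of $Q$.
\end{thm*}

The operators $B_s$ are determined, by linear algebra, from finitely many Euler characteristics on spaces of broken orbits. If line bundles separate the fixed points, we obtain a presentation of the twisted quantum $K$-ring, and all its structure constants are rational. We also answer the question of \cite{HK} for targets with finitely many fixed points (Theorem \ref{quasi}).

\begin{thm*}
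If $X$ is a Nakajima quiver variety, or another free symplectic reduction of a cotangent representation, then a balanced input exists with no condition on weights. The quasimap fundamental solution is a scalar multiple of $V$.
\end{thm*}

The wall-crossing formula of Zhang--Zhou \cite{ZZ} already relates quasimaps to stable maps, at an input computed from the GIT presentation. What is new in the last theorem is that the input is characterized by $X$ itself.

Several of our tools are borrowed. Rigidity and the degree bounds of stable envelopes come from \cite{Ok,OS}. The use of Steinberg correspondences and unbroken curves comes from \cite{BMO,MO}. Equations of ABRR type \cite{ABRR} define the wall operators in \cite{OS}. Kononov and Smirnov \cite{KS,Sm} obtain Gauss decompositions of wall operators, and candidate difference equations, from elliptic stable envelopes and a 3d mirror. We assume no mirror and no quantum group action. The main new argument is the vanishing of the obstructions to balancing, in Section \ref{existence}.

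We do not treat unpolarized resolutions or non-isolated fixed points. The condition on weights cannot simply be deleted; see Section \ref{counter}.

\section{Twisted $K$-Theoretic Gromov--Witten Invariants}

\subsection{Basic Setup}

Let $X$ be a smooth connected complex variety with an action of a torus $\sT$ and a surjective projective $\sT$-morphism $\pi:X\to X_0$ to an affine variety. We fix:
\begin{itemize}
\item a lattice $\sP$ with a homomorphism to $\operatorname{Pic}_\sT(X)$, and $\theta\in\sP$ with ample image;
\item a monoid $\Eff\subset\sP^\vee$ containing the classes of complete curves, such that all elements of $\sP_\R$ near $\theta$ are positive on $\Eff\setminus0$.
\end{itemize}
An element of $\sP_\R$ is \emph{positive} if it is positive on $\Eff\setminus0$. We write $\gamma\le d$ if $d-\gamma\in\Eff$. For $s\in\sP_\R$, a degree $d$ is \emph{$s$-integral} if $\br{s,d}\in\Z$, and $Q\mapsto Qq^s$ is the substitution $Q^d\mapsto Q^dq^{\br{s,d}}$.

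Let $K$ be $K_\sT(X)$ with coefficients extended to a $\lambda$-algebra. The Adams operations satisfy $\Psi^kQ^d=Q^{kd}$ and $\Psi^kq=q^k$. Put $\PE(g)=\exp\sum_{k\ge1}\Psi^k(g)/k$. The Euler class of a line bundle is $\Eu(x)=1-x^{-1}$. An \emph{input} is a series $t=\sum_{e>0}t_eQ^e$ with $t_e\in K$.

\subsection{Two-point operators}

For $d>0$, let $M_d$ be the stack of genus-zero stable maps $f:\Sigma\to X$ with two named points $x_0,x_\infty$ and any number of unordered points $y_j$. Each $y_j$ carries a label $e_j>0$, and the \emph{total degree} $f_*[\Sigma]+\sum e_j$ equals $d$. The map $\ev_0:M_d\to X$ is proper.

A type-I twisting \cite[\S1.2]{HK} is given by an invertible multiplicative class $C$ and a class $H\in K_\sT(X)$. Put $E=R\Gamma(\Sigma,f^*H)-\ev_0^*H$. For a class $\cL$ on $M_d$, define an operator on $K$ by
\[
\br{\cL}_d\,v=\ev_{0*}\Big(\cO^\vir\otimes C(E)\otimes\bigotimes_j\ev_{y_j}^*t_{e_j}\otimes\cL\otimes\ev_\infty^*v\Big).
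\]
The insertions at the $y_j$ are permutable in Givental's sense. Subtracting $\ev_0^*H$ amounts to raising an index with the twisted pairing. With $L_0,L_\infty$ the cotangent lines, the fundamental solution is
\[
V(Q,q)=1+\sum_{d>0}Q^d\Big\langle\frac1{1-qL_0}\Big\rangle_d .
\]

\subsection{Boundary divisors}

The \emph{spine} of $\Sigma$ is the chain of components joining $x_0$ to $x_\infty$. The \emph{degree} of a node of the spine is the total degree on its $x_0$ side. By stability, these degrees increase strictly along the spine.

For $0<\gamma<d$, let $D_\gamma$ be the virtual divisor of curves having a node of degree $\gamma$. Put
\[
N_\gamma=\cO(D_\gamma),\qquad N_0=L_0^{-1},\qquad N_d=L_\infty^{-1},\qquad N^\varphi=\bigotimes_{0\le\gamma\le d}N_\gamma^{\varphi(\gamma)}
\]
for $\varphi:\Eff\to\Z$. Let $\delta_\beta$ be the indicator function of $\beta$.

\begin{lem}\label{relations}
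For $0<\beta<d$ and $P\in\sP$:
\begin{enumerate}
\item[(i)] $\br{N^\varphi}_d-\br{N^{\varphi-\delta_\beta}}_d=\br{N^\varphi}_\beta\,\br{N^{\varphi(\beta+\cdot)}}_{d-\beta}$;
\item[(ii)] $N^{\varphi+1}\cong N^\varphi$ and $N^{\br{P,\cdot}}\cong\ev_0^*P^{-1}\otimes\ev_\infty^*P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The left side is the operator defined by $D_\beta=M_\beta\times_XM_{d-\beta}$. On this divisor $E$ is additive, and $N_\gamma$ restricts to $N_\gamma\boxtimes N_{\gamma-\beta}$, where a factor with index out of range is trivial. Now apply the gluing formula for $\cO^\vir$ \cite{Lee}, \cite[\S2]{HK}.

(ii) These are the relations of \cite[Theorem 1]{LP}, in the following form. For a line bundle $\mathcal P$ on the universal curve, $x_\infty^*\mathcal P\otimes x_0^*\mathcal P^{-1}$ is canonically $L_\infty^{-\deg\mathcal P}$ twisted by the divisors of the nodes of the spine. The multiplicity of a node is the degree of $\mathcal P$ on its $x_0$ side. This is immediate for bundles from the base, for $\cO(x_\infty)$, and for either half of the curve over a boundary divisor, and such bundles generate. Take $\mathcal P=\cO(x_0)$ and $\mathcal P=f^*P\big(\sum\br{P,e_j}y_j\big)$.
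\end{proof}

\section{$q$-difference Modules}

\subsection{Wall operators}

For $s\in\sP_\R$ write $\lfloor s\rfloor$ for the function $\gamma\mapsto\lfloor\br{s,\gamma}\rfloor$. Define
\begin{align*}
B_s(Q)&=1+\sum_{d>0\ s\text{-integral}}Q^dB_{s,d},\qquad B_{s,d}=\br{N^{\lfloor s\rfloor}}_d,\\
V_s(Q,q)&=1+\sum_{d>0}\ \sum_{k\ge\br{s,d}}Q^dq^k\Big\langle L_0^k\otimes\bigotimes_{0<\gamma<d}N_\gamma^{\lfloor\br{s,\gamma-d}\rfloor}\Big\rangle_d .
\end{align*}
Thus $V_0=V$, and $B_0$ is the operator of the quantum pairing. Let $V_{s\pm}$ be the coefficientwise limit of $V_{s\pm\epsilon\xi}$ as $\epsilon\downarrow0$, for any positive $\xi$.

\begin{thm}\label{factor}
We have $V_{s-}=V_s=V_{s+}\,B_s(Qq^s)$. For $P\in\sP$, we have $V_{s+P}(Q,q)=P^{-1}V_s(Qq^P,q)P$ and $B_{s+P}=P^{-1}B_sP$.
\end{thm}

\begin{proof}
The second assertion follows from Lemma \ref{relations}(ii), and $V_{s-}=V_s$ is clear.

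Fix $d$. Passing from $s$ to $s+$ has two effects. It removes the term $k=\br{s,d}$, if there is one; by Lemma \ref{relations}(ii) this term is $q^{\br{s,d}}B_{s,d}$. It also lowers by one the exponent of each $N_\beta$ for which $n=\br{s,d-\beta}$ is an integer.

Lower these exponents one at a time, in order of increasing $\br{\theta,\beta}$. By Lemma \ref{relations}(i), the step at $\beta$ subtracts a product of two operators. The exponents in the left factor have been lowered, and those in the right factor have not. Add $n$ to all exponents in both factors. The right factor becomes $B_{s,d-\beta}$, and the left factor becomes the coefficient of $Q^\beta q^{k-n}$ in $V_{s+}$. Summing over $\beta$ and $k$ gives the result.
\end{proof}

\subsection{$q$-shift operators}

Moving $s$ along a ray gives the following. An arrow shows the direction in which $r$ increases.

\begin{cor}\label{shift}
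For positive $\xi\in\sP_\R$ and positive $P\in\sP$,
\begin{gather}
V=\overleftarrow{\prod_{r\ge0}}B_{r\xi}(Qq^{r\xi}),\label{Vproduct}\\
P^{-1}V(Qq^P,q)=V(Q,q)A_P(Q,q),\qquad A_P=\Big(\overrightarrow{\prod_{0\le r<1}}B_{rP}(Qq^{rP})^{-1}\Big)P^{-1}.\label{qde}
\end{gather}
\end{cor}

So $A_P$ is the shift operator of \cite{GT,IMT} and \cite[\S4.3]{HK}. As in \cite[Corollary 2.9]{IMT}, the operator $A_P(Q,1)$ is quantum multiplication by a deformation of $P^{-1}$. Indeed, add $\delta vQ^e$ to $t$, where $\delta^2=0$ and $\Psi^k\delta=0$ for $k>1$. By the quantum differential equation, $V$ changes by $\delta Q^eV(v\star)/(1-q)$. The coefficients of $A_P$ remain polynomial in $q$, so $A_P(Q,1)$ commutes with $v\star$.

\section{Symplectic Resolutions}

\subsection{Assumptions}

From now on $\sT=\sA\times\C^*$, with coordinate $u$ on $\C^*$, and we assume:
\begin{itemize}
\item $X$ is symplectic, $\sA$ preserves the form, and $\C^*$ contracts $X_0$ to a point. The form identifies $TX$ with $\hbar^{-1}T^*X$, where $\hbar$ is a nonzero power of $u$.
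\item $X^\sA$ is finite.
\item $H\in K_\sT(X)$ is a \emph{polarization}: $TX=H+\hbar^{-1}H^\vee$.
\end{itemize}
The twisting is the level structure \cite{RZ}
\[
C(E)=(-1)^{\rk E}\det(E)^{-1}.
\]
We call $X$ \emph{primitive} if the weight of every complete $\sT$-invariant curve restricts to a primitive character of $\sA$.

Put $h=u-1$ and $\fo=\Q[u]_{(h)}$. Let $R=\fo[\sA^\vee]$ and $K=K_\sT(X)\otimes_{\Z[u^{\pm1}]}\fo$. We view $K$ inside $R^{X^\sA}$ by restriction, and we write operators as matrices in these coordinates. Vectors are identified with diagonal matrices.

A generic cocharacter near the contracting one paves $X$ by affine spaces. The structure sheaves of their closures form the \emph{cell basis} of $K$. It is triangular, and its diagonal entry at $p$ is a product of factors $1-w$, where each $w$ is the weight of a complete invariant curve. The product is empty only for the open cell. In particular $K\cap h^mR^{X^\sA}=h^mK$.

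\subsection{Bounded operators}

A primitive cocharacter $\sigma$ of $\sA$ is \emph{generic} if it pairs nontrivially with every nontrivial $\sA$-weight of the $T_pX$ and the $H_p$. Then $X^\sigma=X^\sA$, and $\sigma$ defines a grading $R=\bigoplus R_j$.

Let $\Lambda_\sigma$ be obtained from $R$ by inverting $1-w$ for all $w\in\sT^\vee$ of nonzero degree. Each $g\in\Lambda_\sigma$ has a \emph{$\sigma$-expansion} $\sum_{j\ge j_0}g_j$ with $g_j\in R_j$. Write $g^\sigma=g_0$, and put $\Lambda=\bigcap_\sigma\Lambda_\sigma$.

We call $g\in\Lambda$ \emph{bounded} if, for every generic $\sigma$, its expansion has no terms of negative degree. It is \emph{bounded mod $h^m$} if all such terms are divisible by $h^m$. Both properties are preserved by sums, products and Adams operations. In statements mod $h^m$ we allow $m=\infty$, meaning equality.

\begin{lem}\label{const}
\begin{enumerate}
\item[(i)] If $g\in\Lambda$ is bounded mod $h^m$, then $g^\sigma\in\fo+h^mR$.
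\item[(ii)] If $v\in K$ and all $v|_p$ lie in $R_0+h^mR$, then $v\in R_0+h^mK$. In particular, if $v$ is bounded mod $h^m$, then $v\in\fo+h^mK$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The expansion of $g$ is the same sum of monomials for all directions near $\sigma$. A nontrivial $\sA$-character of degree zero has negative degree for one of them.

(ii) Subtract an element of $R_0$ so that $v$ vanishes mod $h^m$ at the fixed point of the open cell. Suppose some coordinate of $v$ in the cell basis is nonzero mod $h^m$, and take the first one, at $p$. Then $v|_p$ is, mod $h^m$, a nonzero multiple of a nonempty product $\prod(1-w)$. Such an element is not homogeneous.
\end{proof}

Let $\eta_p=\prod(1-\hbar x)$, the product over the weights $x$ of $H_p$ that are nontrivial on $\sA$, taken with their virtual multiplicities. For a matrix $G$ put $\hat G_{pp'}=\eta_p^{-1}G_{pp'}\eta_{p'}$. Define $\lambda_p\in\sP^\vee$ by letting $\br{P,\lambda_p}$ be the $\sigma$-weight of $P|_p$, and put $s(p)=\br{s,\lambda_p}$.

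\begin{mydef}
A matrix $G$ is \emph{$s$-bounded along $\sigma$} if the expansion of each $\hat G_{pp'}$ has no terms of degree below $s(p')-s(p)$. The terms of exactly that degree form its \emph{symbol} $G^\sigma$. It is \emph{$s$-bounded} if this holds along every generic $\sigma$. An input is \emph{balanced} if $B_0$ is $0$-bounded.
\end{mydef}

Symbols are multiplicative. A diagonal matrix is $s$-bounded exactly when its entries are bounded.

\subsection{Rigidity}

Fix a generic $\sigma$. Let $X^\pm$ be the set of points that have a limit under $\sigma(a)^{\pm1}$ as $a\to0$. It is the preimage of a closed subset of $X_0$. Let $K^\pm\subset K$ be the span of the classes supported on $X^\pm$.

We call $G\in\operatorname{End}_RK$ a \emph{Steinberg operator} if it preserves $K^+$ and $K^-$. Since $\pi\circ\ev_0=\pi\circ\ev_\infty$, every $\br{\cL}_d$ is a Steinberg operator.

\begin{lem}\label{rigid}
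Let $G$ be a Steinberg operator. Suppose that, mod $h^m$, its off-diagonal part is $s$-bounded along $\pm\sigma$ and has zero symbol along $\sigma$. Then $G$ is congruent mod $h^m$ to multiplication by $G(1)\in K$.
\end{lem}

\begin{proof}
Say that $g$ has \emph{size} $b$ if its $\sigma$-expansion has degrees $\ge b$ and its $(-\sigma)$-expansion has $\sigma$-degrees $\le b$. An element of $R$ of size $b$ is homogeneous of degree $b$.

The closures of the attracting cells give a basis $\xi_p$ of $K^+$. It is triangular for the order defined by $\theta(p)$. Put $\Xi_{p'p}=\eta_{p'}^{-1}\xi_p|_{p'}$. For both $\xi_p|_p$ and $\eta_p$, the top degree minus the bottom degree is half the sum of the absolute $\sigma$-weights of $T_pX$. Hence $\Xi_{pp}^{\pm1}$ has size $\pm(b_p-s(p))$ for some real $b_p$.

The extreme coefficients of $\xi_{p'}|_{p'}$ are units of $\Z[\sT^\vee]$. By division with remainder we may subtract multiples of the $\xi_{p'}$ from $\xi_p$, one $p'$ at a time, until each $\Xi_{p'p}$ has size $b_p-s(p')$. This is the usual construction of stable envelopes for a circle. Then $(\Xi^{-1})_{pp'}$ has size $s(p')-b_p$.

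The matrix of $G$ in the basis $\xi$ is $\Xi^{-1}\hat G\Xi$, and it has entries in $R$. Consider an entry $(p,p')$ outside the triangle that supports $\Xi$. The diagonal of $G$ does not contribute to it. So, mod $h^m$, it has size $b_{p'}-b_p$ and has no term of that degree. It therefore vanishes, and $G$ is triangular mod $h^m$.

The same argument with $K^-$ shows that $G$ is triangular for the opposite order. So $G$ is diagonal mod $h^m$.
\end{proof}

\section{Localization}

\subsection{Blocks}

A finite cover of $\sigma$ acts on the domain of a $\sigma$-fixed stable map. The \emph{speed} $\varepsilon\in\Q$ of a component of the spine is the weight of its tangent line at the end nearer to $x_0$. A component has speed zero exactly when it is contracted. The other components of the spine have only two fixed points, so nothing else is attached to them.

Cut the spine at the nodes where the speed changes, and call the pieces \emph{blocks}. A block of speed zero, together with the trees attached to it, is a \emph{vertex}. Any other block is an \emph{edge}.

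Let $F_d^\varepsilon(p,p')\subset M_d^\sigma$ be the open and closed substack of maps that consist of one block of speed $\varepsilon$, with $f(x_0)=p$ and $f(x_\infty)=p'$. It is proper, because fixed curves lie in the central fiber of $\pi$. Let $\br{\cL}^\varepsilon_d$ be the matrix of the contributions of these substacks to $\br{\cL}_d$ under virtual localization \cite{KSa}.

Suppose the blocks have speeds $\varepsilon_1,\dots,\varepsilon_r$ and meet at nodes of degrees $\gamma_1<\dots<\gamma_{r-1}$. Then $N_{\gamma_i}$ has weight $\varepsilon_{i+1}-\varepsilon_i$, and smoothing the node contributes $1/(1-N_{\gamma_i}^{-1})$. Expanding these factors, with $\gamma_0=0$ and $\gamma_r=d$, gives
\begin{equation}\label{blocks}
\br{N^\varphi}_d=\sum\pm\prod_{i=1}^r\br{N^{\varphi'(\gamma_{i-1}+\cdot)}}^{\varepsilon_i}_{\gamma_i-\gamma_{i-1}},
\qquad\varphi'=\varphi+\sum_{0<i<r}n_i\delta_{\gamma_i}.
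\end{equation}
The sum is over all speeds, degrees and integers $n_i$, subject to the following rule. If $\varepsilon_{i+1}<\varepsilon_i$, then $n_i\le0$. If $\varepsilon_{i+1}>\varepsilon_i$, then $n_i\ge1$ and the node contributes a sign.

On a fixed locus of nonconstant maps, the symplectic form gives a surjective $\sA$-invariant cosection of the obstruction sheaf. The obstruction cone is supported in its kernel \cite{KL}. Hence
\begin{equation}\label{cosection}
\text{on every such locus, $\cO^\vir$ is divisible by $1-\hbar$, and so by $h$.}
\end{equation}

\subsection{Vertices}

The diagonal matrix $\br{N^\varphi}_d^0$ is the total contribution of the $\sT$-fixed maps with contracted spine. So it does not depend on $\sigma$, and its entries lie in $\Lambda$. Let $V^0$ and $B_s^0$ be obtained from $V$ and $B_s$ by replacing $\br{\ }_d$ with $\br{\ }^0_d$. Define the diagonal series $\tau=\sum_{d>0}\tau_dQ^d$ by $B_0^0=\PE(\tau)$.

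\begin{lem}\label{vertex}
\begin{enumerate}
\item[(i)] $V^0=\PE\big(\tau/(1-q)\big)$ and $B_s^0=\PE\big(\sum_{e\ s\text{-integral}}\tau_eQ^e\big)$.
\item[(ii)] Each $\br{N^\varphi}^0_d$ is a polynomial over $\Q$ in the $\Psi^k\tau_e$, homogeneous of degree $d$ if $\Psi^k\tau_e$ has degree $ke$.
\item[(iii)] The entries of $\tau_d-t_d$ are divisible by $h$. They are polynomials over $\Lambda$ in the $\Psi^k(t_e|_p)$ with $e<d$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A vertex at $p$ is a stable curve carrying $x_0$, $x_\infty$ and unordered further points. At each further point there is a marking $y_j$ or a fixed tree. As in \cite{G2}, the sum over vertices is thus a two-point function in the $S_n$-equivariant theory of a point. Its input $\mathbf t(L)$ is $t|_p$ plus the sum over trees. The sign in $C$ is what makes $C(\bigoplus E_i)$ the graded tensor product of the $C(E_i)$ when trees are permuted. Since $\mathbf t$ has no poles at roots of unity, it may be replaced by a Laurent polynomial to any given order in $Q$.

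The main theorem of \cite{G3} states that every value of the $J$-function of a point has the form $(1-q)\PE(\rho/(1-q))\,g(q)$, with $\rho$ independent of $q$ and $g$ a Laurent polynomial in each degree. Apply it to $\mathbf t+\delta$, where $\delta^2=0$ and $\Psi^k\delta=0$ for $k>1$. The coefficient of $\delta$ gives $V^0_{pp}=\PE(\rho/(1-q))\,g'(q)$, with $g'$ again Laurent in each degree. Both $V_{pp}^0$ and the exponential are regular at $q=0$ and equal $1$ at $q=\infty$. So $g'=1$, and setting $q=0$ identifies $\rho$ with $\tau$.

The vertex operators satisfy Lemma \ref{relations}, and hence \eqref{Vproduct}. For positive $s$, take logarithms in \eqref{Vproduct} with $\xi=s$, and collect the monomials $Q^dq^k$ with $k=\br{s,d}$. This gives $B_s^0$. The general case follows by translating $s$ by a multiple of $\theta$.

(ii) By Lemma \ref{relations} and induction on $d$, it suffices to treat $\br{L_0^k}_d^0$ for $k\in\Z$. Up to sign, these are the coefficients of the expansions of $V^0$ at $q=0$ and $q=\infty$.

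(iii) By localization, the entries of $\br{1}^0_d$ are polynomials over $\Lambda$ in the $\Psi^k(t_e|_p)$. The class $t_d$ enters only through the three-pointed constant map, which contributes $t_d$. By \eqref{cosection}, only constant maps contribute mod $h$. They give $\PE(t)$, since $H^*(\overline M_{0,n},\cO)=\C$.
\end{proof}

\subsection{Edges}

Let $\kappa_p$ be the sum of the absolute values of the negative $\sigma$-weights of $H_p$, with virtual multiplicities. Let $Z$ be the diagonal matrix with entries $Z_p=Q^{\lambda_p}\hbar^{-\kappa_p}$.

\begin{lem}\label{edge}
Let $\varepsilon\neq0$ and $\nu=1/\varepsilon$.
\begin{enumerate}
\item[(i)] If a line bundle $\cL$ has $\sigma$-weight $b$ on $F^\varepsilon_d(p,p')$, then the expansion of $\eta_p^{-1}(\br{\cL}_d^\varepsilon)_{pp'}\eta_{p'}$ has degrees $\ge b$.
\item[(ii)] Let $Y_\nu$ be the symbol of $1+\sum_{d\ s\text{-integral}}Q^d\br{N^{\lfloor s\rfloor}}_d^\varepsilon$. Then
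\[
(Y_\nu-1)_{pp'}\in h\,\Z[\sT^\vee]\,Q^{\nu(\lambda_p-\lambda_{p'})}.
\]
This entry vanishes unless $\operatorname{sign}(\nu)(\lambda_p-\lambda_{p'})$ is $>0$ and $s$-integral, and the denominator of $\nu$ divides a $\sigma$-weight of $T_pX$.
\item[(iii)] If $\nu$ and $\nu+1$ have the same sign, then $Y_{\nu+1}=ZY_\nu Z^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The domain is a chain, so $\omega_\Sigma(x_0+x_\infty)$ is trivialized by the residue at $x_0$. Serre duality gives
\[
R\Gamma(f^*TX)-T_pX=E-\hbar^{-1}E^\vee+\hbar^{-1}(H_{p'}^\vee-H_p^\vee).
\]
The deformations and automorphisms of the chain have weight zero. The entry in question therefore equals
\[
\chi\Big(F^\varepsilon_d(p,p'),\ \cO^\vir\otimes C(E^{\mathrm{fix}})\otimes\cL\otimes\prod_x\frac{1-\hbar x}{1-x}\Big),
\]
where $x$ runs over the Chern roots of the moving part of $E$. The product expands as $\hbar^{\rk E^{<0}}$ plus terms of positive weight, where $E^{<0}$ is the part of negative weight.

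(ii) and (iii). Comparing weights in Lemma \ref{relations}(ii) gives $d=\nu(\lambda_p-\lambda_{p'})$. So $N^{\lfloor s\rfloor}$ has weight $s(p')-s(p)$ when $d$ is $s$-integral, and $Y_\nu$ is defined. Divisibility by $h$ is \eqref{cosection}.

Write $\nu=\pm n/j$ in lowest terms, and let $F_n$ be the corresponding fixed locus. Its maps satisfy $f(c^{\pm j}y)=\sigma(c^n)f(y)$ for $c\in\C^*$. Their images are fixed by $\sigma(\mu_j)$, so $j$ divides a weight of $T_pX$. They are also invariant under rotation by $\mu_n$.

Let $\mathfrak C$ be the stack of two-pointed chains, and let $\rho:\mathfrak C\to\mathfrak C$ send $\Sigma$ to $\Sigma/\mu_n$. The invariance just noted gives $F_n=F_1\times_{\mathfrak C,\rho}\mathfrak C$. The fixed parts of $R\Gamma(f^*TX)$ and of $E$ are pulled back from $F_1$.

On a chart $B\mathbb G_m\times[\mathbb A^1/\mathbb G_m]^{r-1}$ of $\mathfrak C$, the map $\rho$ is the $n$th power on every factor. Thus it is flat, and it is a $\mu_n$-gerbe over the $n$th root stack along the boundary divisors. It follows that $\cO^\vir_{F_n}=\rho^*\cO^\vir_{F_1}$ and $\rho^*N_\gamma=N_{n\gamma}^n$.

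The gerbe acts faithfully on $N_d$ and trivially on the boundary divisors. Hence $\rho_*N^{\lfloor s\rfloor}=0$ unless $d/n$ is $s$-integral. In that case pushforward divides the boundary multiplicities by $n$ and rounds down. Since $\lfloor\lfloor nb\rfloor/n\rfloor=\lfloor b\rfloor$, we get $\rho_*N^{\lfloor s\rfloor}=N^{\lfloor s\rfloor}$.

This proves (ii). It also shows that the coefficient of $Q^d$ in $(Y_\nu-1)_{pp'}$ depends on $n$ only through $\hbar^{\rk E^{<0}}$. By localization on the chain, the $\sigma$-character of $E$ is $(H_{p'}-H_p)/(1-a^\varepsilon)$. Expand it at $a=0$. A weight $b<0$ of $H_{p'}-H_p$ contributes $\lceil|b\nu|\rceil$ to $\rk E^{<0}$ if $\nu>0$, and $1-\lceil|b\nu|\rceil$ if $\nu<0$. Other weights contribute nothing. In both cases, replacing $\nu$ by $\nu+1$ adds $\kappa_{p'}-\kappa_p$ to the rank. This proves (iii).
\end{proof}

Define the following products, with $\nu$ increasing from left to right:
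\[
U_+=\prod_{\nu>0}Y_\nu,\qquad U_-=\prod_{\nu<0}Y_\nu,\qquad
\Pi_+=\prod_{0<\nu\le1}Y_\nu,\qquad\Pi_-=\prod_{-1\le\nu<0}Y_\nu .
\]
They are unitriangular, and they depend on $s$ but not on $t$. The last two are finite. By Lemma \ref{edge}(iii), they satisfy the ABRR equations $U_+=\Pi_+ZU_+Z^{-1}$ and $U_-=Z^{-1}U_-Z\,\Pi_-$. For the nonzero off-diagonal entries these read
\begin{equation}\label{abrr}
(U_+)_{pp'}=\sum_{p''\neq p}\frac{(\Pi_+)_{pp''}\,Z_{p''}/Z_{p'}}{1-Z_p/Z_{p'}}(U_+)_{p''p'},\qquad
(U_-)_{pp'}=\sum_{p''\neq p'}(U_-)_{pp''}\frac{(\Pi_-)_{p''p'}\,Z_{p''}/Z_p}{1-Z_{p'}/Z_p}.
\end{equation}
In particular $U_\pm$ are rational in $Q$.

A \emph{root} is a difference $\lambda_p-\lambda_{p'}>0$. The \emph{walls} are the hyperplanes $\br{s,\alpha}=k$, where $\alpha$ is a root and $k\in\Z$. If $s$ is on no wall, then $U_\pm=1$.

For each $d>0$, choose $s_d\in\sP_\R$ whose integral degrees are exactly $\Z d$. For all but finitely many $d$, the point $s_d$ is on no wall.

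\subsection{Gauss decomposition}

\begin{prop}\label{gauss}
Suppose $\tau$ is bounded mod $h^m$. Then $B_s-B_s^0$ is $s$-bounded mod $h^{m+1}$, and mod $h^{m+1}$ its symbol is
\[
U_+\Delta U_--\Delta,\qquad\Delta=\PE\Big(\sum_{e\ s\text{-integral}}\tau_e^\sigma Q^e\Big).
\]
For the coefficient of $Q^d$, the hypothesis is needed only for $\tau_e$ with $e<d$.
\end{prop}

\begin{proof}
The difference consists of the terms of \eqref{blocks}, for $\varphi=\lfloor s\rfloor$, that contain an edge. An edge is divisible by $h$. By Lemma \ref{vertex}(ii), we may therefore discard the terms of negative degree in the vertex factors.

Let $\vartheta_i\in[0,1)$ be the fractional part of $\br{s,\gamma_i}$. By Lemma \ref{relations}(ii), the weight of $N^{\varphi'}$ is
\[
s(p')-s(p)+\sum_i(n_i-\vartheta_i)(\varepsilon_{i+1}-\varepsilon_i).
\]
Every summand is nonnegative. The factors $\eta$ telescope, so Lemma \ref{edge}(i) gives boundedness.

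The sum vanishes exactly when all $n_i$ and $\vartheta_i$ are zero, which forces $\varepsilon_1>\dots>\varepsilon_r$. In that case each block has $s$-integral degree and carries $N^{\lfloor s\rfloor}$. Positive speeds give $U_+$, speed zero gives $\Delta$, and negative speeds give $U_-$.
\end{proof}

By induction on the degree, $t$ is balanced if and only if $\tau$ is bounded. In that case every $B_s$ is $s$-bounded, with symbol $U_+\Delta U_-$.

\section{Rationality}

Fix a generic $\sigma$ and a fixed point $p_0$. For a balanced input, let $c=\sum c_eQ^e$ be the entry of $\tau^\sigma$ at $p_0$. By Lemma \ref{const}(i), $c_e\in\fo$. Put
\[
\bar V=\PE\Big(\frac{-c}{1-q}\Big)V,\qquad
\bar B_s=\Delta_{p_0}^{-1}B_s,\qquad\bar\Delta=\Delta_{p_0}^{-1}\Delta .
\]
Equations \eqref{Vproduct} and \eqref{qde} hold for $\bar V$ and $\bar B_s$. Write $\bar A_P$ for the resulting shift operator.

\begin{thm}\label{rational}
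Let $t$ be balanced.
\begin{enumerate}
\item[(i)] The series $\bar B_s$ and $\bar V$ do not depend on $t$.
\item[(ii)] If $s$ is on no wall, then $\bar B_s=1$.
\item[(iii)] The operators $\bar B_s^{\pm1}$ are rational in $Q$, with poles only along divisors $u^jQ^e=1$.
\end{enumerate}
Thus $\bar A_P$ is a finite product of rational operators.
\end{thm}

\begin{proof}
Let $\mathcal B$ be the $R_0$-algebra of Steinberg operators that are $s$-bounded along $\pm\sigma$. By Lemmas \ref{rigid} and \ref{const}(ii), an element of $\mathcal B$ with diagonal symbol is a scalar. In particular the symbol map is injective on $\mathcal B$. Put $\Bbbk=\Frac R_0$, and let $\mathcal B^\sigma$ be the finite-dimensional $\Bbbk$-span of the symbols.

Consider the following linear conditions on a diagonal matrix $\Delta'$ over $\Bbbk[[Q]]$:
\begin{equation}\label{linear}
U_+\Delta'U_-\in\mathcal B^\sigma[[Q]],\qquad\Delta'_{p_0}=1 .
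\end{equation}
They do not involve $t$, and $\bar\Delta$ satisfies them. A lowest coefficient of a nonzero solution of the homogeneous system would be a diagonal element of $\mathcal B^\sigma$ with a zero entry, hence zero. So the solution is unique, also over the fraction field of $\Bbbk[[Q]]$.

By \eqref{abrr}, the system has coefficients in $\Bbbk(Q)$. Therefore $\bar\Delta$ is rational, and so is $\bar B_s$, which is recovered linearly from its symbol. Uniqueness and \eqref{Vproduct} give (i). If $U_\pm=1$, then $\Delta'=1$ is the solution, which gives (ii).

It remains to locate the zeros and poles of $\bar\Delta$. Applying (ii) to $s_e$ shows that $\tau_e^\sigma=c_e$ for all but finitely many $e$. The matrix $\bar\Delta$ for $s_e$ is $\prod_{k\geq1}\PE\big((\tau^\sigma_{ke}-c_{ke})Q^{ke}\big)$. By descending induction, $\PE(gQ^e)$ is rational for each entry $g\in\fo$ of $\tau^\sigma_e-c_e$.

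This means that $g(u^k)=\sum n_i\alpha_i^k$ for all $k\ge1$, with $n_i\in\Z$ and $\alpha_i$ algebraic over $\Q(u)$. The poles of the functions $g(u^k)$ then lie in a fixed finite set, so $g$ is a Laurent polynomial. Distinct geometric progressions are linearly independent, so $g\in\Z[u^{\pm1}]$. Hence, for every $s$, the entries of $\bar\Delta$ are finite products of factors $(1-u^jQ^e)^{\pm1}$. Together with \eqref{abrr}, this proves (iii).
\end{proof}

By Theorem \ref{factor}, the ordered product of the $\bar B_s(Qq^s)$ along a path made of positive segments depends only on its endpoints. These are the dynamical braid relations, proved for quiver varieties in \cite{OS}.

\begin{exmp}
Let $X=T^*\mathbb P^1$, $H=T\mathbb P^1$ and $s=0$. Put $\alpha=(1-\hbar)Q/(1-\hbar Q)$. With the fixed points suitably ordered,
\[
U_+=\begin{pmatrix}1&-\hbar\alpha\\0&1\end{pmatrix},\qquad
U_-=\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix},\qquad
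\mathcal B^\sigma=\operatorname{span}\Big\{1,\begin{pmatrix}1&\hbar\\1&\hbar\end{pmatrix}\Big\}.
\]
Then \eqref{linear} gives $\Delta_1/\Delta_2=(1-Q)(1-\hbar^2Q)/(1-\hbar Q)^2$. The eigenvalues of $B_0$ have ratio $(1-\hbar^2Q)/(1-Q)$.
\end{exmp}

\section{Existence of Balanced Inputs}\label{existence}

\begin{thm}\label{exist}
If $X$ is primitive, then it has a balanced input with $c=0$ and with coefficients in $K_\sT(X)$.
\end{thm}

By Lemma \ref{vertex}(iii), we can change $\tau_d$ by any element of $K$. We must show that its unbounded part is such an element. This follows from rigidity when $s_d$ is on no wall. For the remaining degrees we work $h$-adically and use the multiples of $d$.

\subsection{Vanishing of obstructions}

\begin{prop}\label{obstruction}
Let $X$ be primitive and $1\le m<\infty$. Suppose $\tau$ is divisible by $h$ and bounded mod $h^m$. Then for each $d$ there is $v\in K$ such that $\tau_d-v$ is bounded mod $h^{m+1}$.
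\end{prop}

\begin{proof}
Call a vector \emph{removable} if it differs from an element of $K$ by a vector bounded mod $h^{m+1}$. Removable vectors form a $\Q$-vector space stable under Adams operations.

\smallskip
\noindent\emph{Step 1: almost all degrees.}
Suppose $s=s_d$ is on no wall. By Proposition \ref{gauss}, $B_{s,d}-\tau_d$ is $s$-bounded with zero symbol mod $h^{m+1}$. By Lemma \ref{rigid}, $B_{s,d}$ is congruent to some $v\in K$. So $\tau_d$ is removable. Moreover $v$ is bounded mod $h^m$, so Lemma \ref{const}(ii) shows that $\tau_d^\sigma$ is scalar mod $h^m$.

Only finitely many degrees remain. By descending induction, we may fix $d$ and assume that $\tau_{jd}$ is removable for all $j\ge2$. Put $s=s_d$ and $z=Q^d$.

\smallskip
\noindent\emph{Step 2: a recurrence.}
Choose vectors $g_j$ over $h\fo$ with $g_j\equiv\tau^\sigma_{jd}$ mod $h^m$, and with $g_j$ scalar for almost all $j$. Put
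\[
G=\PE\Big(-\sum_j g_{j,p_0}z^j\Big)B_s=\sum_kG_kz^k,\qquad
\Delta'=\PE\Big(\sum_j(g_j-g_{j,p_0})z^j\Big).
\]
The last sum is finite. By Proposition \ref{gauss}, mod $h^{m+1}$ the off-diagonal part of $G$ is $s$-bounded, and its symbol is the off-diagonal part of $U_+\Delta'U_-$.

Fix a sufficiently divisible integer $\ell$. Let $\mathcal Q$ be the ring of series
\[
\sum_{j\ge0}h^j\frac{F_j(z)}{(1-z^\ell)^j},\qquad F_j\in\Q[\sA^\vee][z],\quad\deg F_j\le j\ell .
\]
It contains $hz^i/(1-\hbar^bz^k)$ whenever $k\mid\ell$ and $0\le i\le k$. Each fraction in a nonzero term of \eqref{abrr} is an $R$-linear combination of these. Indeed, the off-diagonal entries of $\Pi_\pm$ are divisible by $h$, and the restriction $|\nu|\le1$ bounds the degree of the numerator by that of the denominator. So $U_\pm$ have entries in $\mathcal Q$.

For $g\in h\fo$, the coefficient of $h^j$ in $g(u^n)/n$ is a polynomial in $n$ of degree less than $j$. Hence $\PE(gz^k)\in\mathcal Q$ for $k\mid\ell$, and $\Delta'$ has entries in $\mathcal Q$.

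It follows that $(1-z^\ell)^mU_+\Delta'U_-$ is, mod $h^{m+1}$, a polynomial of degree at most $m\ell$. Take its coefficient of $z^{m\ell+1}$, and put $k_i=1+i\ell$. Lemma \ref{rigid} shows that
\[
\sum_{i=0}^m(-1)^i\binom mi G_{k_i}
\]
is congruent mod $h^{m+1}$ to an element of $K$.

Now consider the diagonal. A product of two factors that are divisible by $h$ and bounded mod $h^m$ is bounded mod $h^{m+1}$. Up to terms bounded mod $h^{m+1}$, the diagonal of $G_k$ is therefore $\sum_{j\mid k}(j/k)\Psi^{k/j}\tau_{jd}$. The terms with $j\ge2$ are removable. So there is $v'\in K$ such that
\begin{equation}\label{recurrence}
\sum_{i=0}^m(-1)^i\binom mi\frac{\Psi^{k_i}\tau_d}{k_i}-h^mv'\quad\text{is bounded mod }h^{m+1}.
\end{equation}
Here Lemma \ref{const}(ii) has been used to take the class in $h^mK$.

\smallskip
\noindent\emph{Step 3: reduction mod $h$.}
Let $\bar K=K/hK\subset\Q[\sA^\vee]^{X^\sA}$, and put
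\[
\Theta=\sum_{i=0}^m(-1)^i\binom mi k_i^{m-1}\Psi^{k_i}.
\]
For each generic $\sigma'$, write the negative part of the $\sigma'$-expansion of $\tau_d$ as $h^mv_{\sigma'}$ mod $h^{m+1}$, with $v_{\sigma'}\in\Q[\sA^\vee]^{X^\sA}$. Since $\Psi^kh\equiv kh$ mod $h^2$, condition \eqref{recurrence} says that $\Theta v_{\sigma'}$ is the negative part of $v'$ mod $h$.

The operator $\Theta$ preserves the span of the nontrivial characters on any ray in $\sA^\vee$. It is injective there, as one sees from the outermost term. Hence the $v_{\sigma'}$ are the negative parts of a single vector $v$ of Laurent polynomials, and $\Theta v-v'$ has constant entries.

Choose the constant terms of $v$ so that it vanishes at $1\in\sA$. The entries of $v'$ all take the same value at $1$, namely its rank. So $\Theta v\in\bar K$. It suffices to show that $v\in\bar K$, since we can then subtract $h^m$ times a lift of $v$ from $\tau_d$.

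\smallskip
\noindent\emph{Step 4: inverting $\Theta$.}
Let $\hat K$ be the completion of $\bar K$ at $1\in\sA$, written in logarithmic coordinates. It is a closed submodule of a free module over a power series ring. It is stable under $\Psi^2$, which acts on degree $j$ by $2^j$. So $\hat K$ contains the homogeneous components of its elements.

On degree $j\ge1$, the operator $\Theta$ acts by $\sum_i(-1)^i\binom mi k_i^{m-1+j}$. Up to sign this is an $m$th difference of $k^{m-1+j}$ at positive arguments, so it is nonzero. Therefore $v\in\hat K$.

The coordinates of $v$ in the cell basis are thus regular at $1$. Their denominators are products of factors $1-w|_\sA$, where $w$ is the weight of a complete invariant curve. By primitivity, each factor is irreducible and vanishes at $1$. So the coordinates are Laurent polynomials, and $v\in\bar K$.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}

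Enumerate the positive degrees in order of increasing $\br{\theta,\cdot}$. Suppose that for the degrees $e$ before $d$ we have chosen $t_e\in hK$ with $\tau_e$ bounded and $c_e=0$. Set the other $t_e$ to zero, and let $\tau_d'$ be the resulting value of $\tau_d$. By Lemma \ref{vertex}(iii), $\tau$ is divisible by $h$, so it is bounded mod $h$.

Suppose that $\tau$ is bounded mod $h^m$. Go through the degrees $e$ in order, starting at $d$. Proposition \ref{obstruction} gives $v$ with $\tau_e-v$ bounded mod $h^{m+1}$. By Lemma \ref{const}(ii) we may take $v\in h^mK$. Replace $t_e$ by $t_e-v$. By Lemma \ref{vertex}(iii), this changes neither the earlier coefficients of $\tau$ nor $\tau$ mod $h^m$. At the end, $\tau$ is bounded mod $h^{m+1}$.

So for each $m$ there is $v_m\in hK$ with $\tau_d'+v_m$ bounded mod $h^m$. For each generic $\sigma$, the degrees occurring in $v_m$ mod $h^m$ are bounded below independently of $m$. The same then holds for its coordinates in the cell basis. We may thus take these coordinates to be supported in a fixed finite subset of $\sA^\vee$.

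Boundedness of $\tau'_d+v$ is now a system of linear equations over the discrete valuation ring $\fo$, in finitely many unknowns. It is solvable mod every power of $h$, so it has a solution $v\in hK$. Take $t_d=v$, and add an element of $h\fo$ to make $c_d=0$. This constructs $t$.

It remains to prove integrality. Since $c=0$, the proof of Theorem \ref{rational} shows that the symbol of $B_{0,d}$ has entries in $\Z[\sT^\vee]$. In the basis $\xi$ of Lemma \ref{rigid}, the entries of $B_{0,d}$ are homogeneous. They are therefore computed from the symbol and the leading terms of $\Xi^{\pm1}$, and they lie in $\Z[\sT^\vee]$.

Hence the coordinates of $B_{0,d}(1)\in K$ in the cell basis lie in $R$ and become integral after multiplication by factors $1-w$ with $w|_\sA\ne1$. So they lie in $\Z[\sT^\vee]$. Finally, $B_{0,d}(1)-t_d$ is a pushforward of classes built from the $t_e$ with $e<d$. By induction $t_d\in K_\sT(X)$. \qed

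\section{Applications}

\subsection{Presentations}

Let $QK^{tw}_t(X)$ be the twisted quantum $K$-ring of \cite{HK} at the permutable input $t$, with coefficients in $\Frac(R)[[Q]]$.

\begin{cor}\label{ring}
Let $t$ be balanced, and suppose that a positive $P\in\sP$ has distinct $\sT$-weights at the fixed points. Then
\[
QK_t^{tw}(X)\cong\Frac(R)[[Q]][y]\big/\det\big(y-\bar A_P(Q,1)\big),
\]
and the structure constants in any basis of $K$ are rational in $Q$.
\end{cor}

\begin{proof}
The operator $\bar A_P(Q,1)$ is a quantum multiplication, and it is rational. It equals $P^{-1}$ at $Q=0$, so $1$ is a cyclic vector. Each $v\in K$ can thus be written as $g(\bar A_P(Q,1))1$, where the polynomial $g$ has rational coefficients. Then $v\star=g(\bar A_P(Q,1))$.
\end{proof}

\subsection{Cotangent bundles and slices}

Let $G$ be a semisimple group of adjoint type, with maximal torus $\sA$, and let $\mathcal F$ be a partial flag variety of $G$. Then $T^*\mathcal F$ is polarized by $T\mathcal F$. Its tangent $\sA$-weights are roots of $G$, which are primitive in the root lattice. So Theorems \ref{rational} and \ref{exist} and Corollary \ref{ring} apply.

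Resolved slices in the affine Grassmannian of $G$ also have roots as their tangent $\sA$-weights \cite{Da}. Theorems \ref{rational} and \ref{exist} apply to those that admit a polarization.

Let $\mu:T^*\mathcal F\to\mathfrak g$ be the moment map. Let $\mathsf e$ be a regular nilpotent element of a Levi subalgebra, and let $S$ be its Slodowy slice.

\begin{prop}
Let $X$ be a connected component of $\mu^{-1}(S)$, with the Kazhdan action and the action of the connected center of the Levi subgroup. Then $X$ has a balanced input, whether or not it is primitive.
\end{prop}

\begin{proof}
The points fixed by the center lie over $\mathsf e$, with at most one over each closed orbit of the Levi subgroup in $\mathcal F$. The normal bundle of $X$ is a constant representation $W$ of even rank, with $W=\hbar^{-1}W^\vee$. Subtracting half of it from $T\mathcal F$ gives a polarization with the same class $E$.

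Restrict a balanced input of $T^*\mathcal F$ to $X$. Stable maps to $X$ are obtained from stable maps to $T^*\mathcal F$ by base change, compatibly with obstruction theories \cite[\S9]{BMO}. So $B_0$ commutes with restriction. No root of $G$ is trivial on the smaller torus. Hence the matrix of $B_0$ for $X$ is a submatrix of the specialized matrix for $T^*\mathcal F$.

Write an entry for $T^*\mathcal F$ as $F/D$, where $D$ is a product of factors $1-\alpha$ over roots of $G$. Boundedness along $\sigma$ says that
\[
\operatorname{ord}_\sigma F-\operatorname{ord}_\sigma D\ge\kappa_{p'}-\kappa_p,
\]
where $\operatorname{ord}_\sigma$ is the lowest degree. Both sides are continuous in $\sigma$, so the inequality holds for cocharacters of the center. Specialization preserves $\operatorname{ord}_\sigma D$ and can only increase $\operatorname{ord}_\sigma F$.
\end{proof}

\subsection{Quasimaps}

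Let $W$ be a representation of $G\times\sT$, with $G$ connected and reductive. Let $\mu$ be the moment map of $W\oplus\hbar^{-1}W^\vee$. Suppose that $G$ acts freely on the $\theta$-semistable locus of $\mu^{-1}(0)$, and that the quotient $X$ satisfies our assumptions with $H=W-\mathfrak g$. Let $\sP$ be the character lattice of $G$, and let $\Eff$ be generated by the degrees of quasimaps.

Define $V^\qm$ and $B_s^\qm$ by replacing $M_d$ with the stack of two-pointed genus-zero stable quasimaps \cite{CKM}. We keep the twisting and use no input. Up to conventions at the two ends and a rescaling of $Q$ by powers of $-\hbar^{1/2}$, the series $V^\qm$ is the capping operator of \cite{Ok,OS}.

\begin{thm}\label{quasi}
The variety $X$ has a balanced input. The series $V^\qm$ and $B_s^\qm$ are scalar multiples of $\bar V$ and $\bar B_s$. In particular, up to scalars they depend only on $X$, $\sT$ and $H$.
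\end{thm}

\begin{proof}
The domain of a stable quasimap is a chain whose components have positive degree. Lemma \ref{relations} and Theorem \ref{factor} hold with the same proofs, and the two-point operators are Steinberg operators.

Base points avoid the nodes and markings, so a fixed component of nonzero speed has none. The edges are therefore the same as for stable maps. The vertices are now chains, so the proof of Lemma \ref{edge}(i) applies to them and shows that they are bounded. The proof of Proposition \ref{gauss} then shows that $B_s^\qm$ is $s$-bounded, with symbol $U_+\Delta^\qm U_-$ for some diagonal $\Delta^\qm=1+O(Q)$.

Suppose we have chosen $t_e$ for $e<d$ with $\tau_e$ bounded, and put $s=s_d$. The off-diagonal parts of $B_{s,d}$ and $B^\qm_{s,d}$ are $s$-bounded. Both have as symbol the coefficient of $Q^d$ in $U_++U_-$. By Lemma \ref{rigid}, $B_{s,d}-B_{s,d}^\qm$ is multiplication by a class in $K$. Subtracting this class from $t_d$ makes $\tau_d$ bounded. This constructs a balanced input.

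Finally, $\Delta^\qm/\Delta_{p_0}^\qm$ solves \eqref{linear}. So $B_s^\qm=\Delta^\qm_{p_0}\bar B_s$, and \eqref{Vproduct} gives the statement for $V^\qm$.
\end{proof}

In the quasimap rings of \cite{PSZ,KPSZ}, the quantum tautological line bundles act by the difference operators at $q=1$. Under the hypothesis of Corollary \ref{ring}, the quasimap ring is therefore isomorphic to $QK_t^{tw}(X)$. This covers the cotangent bundles of all partial flag varieties of type A, extending the case $T^*\mathbb P^N$ in \cite{HK}.

\subsection{A target with no balanced input}\label{counter}

Let $X$ be the minimal resolution of the $A_2$ singularity. It has fixed points $p_1,p_2,p_3$, joined in order by curves $C_1$ and $C_2$. If $C_1$ has weight $w$ at $p_1$, then $C_2$ has weight $w/\hbar$ at $p_2$. Pass to a cover of $\sT$ on which $w^{1/2}$ and $\hbar^{1/2}$ exist. Then $X$ is no longer primitive.

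The class $y$ with restrictions $\big(\hbar^{-1/2}(w^{1/2}-w^{-1/2}),0,0\big)$ satisfies $y+\hbar^{-1}y^\vee=0$ and has odd degree on $C_1$. So there is a polarization of odd degree $k$ on $C_1$. In the degree $d=[C_1]$, the space of two-pointed maps is $C_1\times C_1$, with $\cO^\vir=1-\hbar$. It follows that $\tau_d-t_d$ vanishes at $p_3$, while at $p_2$ it is a nonzero constant times
\[
\frac{w^{-k/2}(1-\hbar/w)}{1-w}=g+(1-\hbar)\frac{w^{1/2}}{1-w}.
\]
Here $g$ is an odd Laurent polynomial in $w^{1/2}$.

If $\tau_d$ were bounded, then $t_d|_{p_2}-t_d|_{p_3}$ would be a nonzero multiple of $g$ plus a constant. This difference vanishes at both points $w^{1/2}=\pm\hbar^{1/2}$, so $g$ would vanish there. The displayed identity shows that it does not.

\end{document}
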